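\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exa}[thm]{Example}
\newtheorem{qst}[thm]{Question}

\newcommand{\af}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\gm}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Cr}{C^*_{\mathrm{r}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Prim}{\mathrm{Prim}}
\newcommand{\Her}{\mathrm{Her}}
\newcommand{\Sp}{\mathrm{sp}}
\newcommand{\ov}{\overline}

\title[Permanence without spectral freeness]{Permanence for crossed products without spectral freeness}
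\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 46L55; Secondary 46L35, 46L40.}

\begin{document}

\begin{abstract}
We prove that reduced crossed products by arbitrary actions of exact discrete groups preserve strong pure infiniteness. For nonexact groups this can fail, even when the algebra is $\mathcal{O}_\infty$.

We also prove a conjecture of Pasnicu and Phillips on hereditary subalgebras of crossed products by finite groups. Their permanence theorems, for exact spectrally free actions and for actions of $\mathbb{Z}/2\mathbb{Z}$, are extended to exact actions which are spectrally free outside a finite subgroup, and so to all actions of all finite groups. The ideal property, in contrast, is not preserved by crossed products by $\mathbb{Z}/2\mathbb{Z}$.
\end{abstract}

\maketitle

We prove that the reduced crossed product of a strongly purely infinite C*-algebra by an exact discrete group is strongly purely infinite (Theorem~\ref{T_Main}). Nothing is assumed about the action, and the algebra need not be simple, separable, unital, or exact. By the recent preprint~\cite{OA}, purely infinite C*-algebras are strongly purely infinite, so the same statement holds for pure infiniteness (Corollary~\ref{C_PI}). No other result here depends on~\cite{OA}.

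Our starting point is the paper~\cite{PP} of Pasnicu and Phillips, which gives permanence theorems for exact spectrally free actions and for arbitrary actions of~$\Z_2$. Its introduction proposes three statements as the most one could hope for. We decide all three.
\begin{itemize}
\item
Pure infiniteness should pass to crossed products by all discrete groups. As just stated, this is true for exact groups. It is false in general, even for an exact action on $\OO_\infty$ (Example~\ref{E_Nonexact}).
\item
Residual~(SP) should pass to crossed products by exact actions which are suitably outer away from a finite normal subgroup. This is true, and normality is not needed. The same holds for the weak ideal property, for residual hereditary (proper) infiniteness, and for pure infiniteness together with the ideal property (Corollary~\ref{C_List}).
\item
The ideal property should be preserved under the same hypotheses. This is false already for $\Z_2$ (Example~\ref{E_IP}), which answers a question left open in \cite{PP0} and~\cite{PP}.
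\end{itemize}
The second item comes from Theorem~\ref{T_Embed}, which contains Conjecture~4.1 of~\cite{PP}. We also show that a group is exact if and only if reduced crossed products by its spectrally free actions preserve the class of purely infinite algebras with the ideal property (Theorem~\ref{T_Iff}). We do not obtain such a characterization using pure infiniteness alone; see Question~\ref{Q_Conv}.

Earlier results on pure infiniteness restrict either the algebra or the action. For simple algebras, outer actions are treated in~\cite{KK} and finite groups in~\cite{JO}. Szab\'o~\cite{Sz} covers all actions of countable amenable groups on Kirchberg algebras, and Gardella~\cite{Ga} covers amenable actions on simple separable unital nuclear $\mathcal{Z}$-stable algebras. For nonsimple algebras, the closest results are due to Kirchberg and Sierakowski. They obtain strong pure infiniteness for exact residually properly outer actions on separable algebras~\cite{KS1} (see~\cite{KM} for Fell bundles), and for trivial actions of exact groups~\cite{KS2}. The $\Z_2$ results of~\cite{PP} were extended to abelian $2$-groups in~\cite{PP2}. Preservation of the weak ideal property was known for finite abelian groups~\cite{PP}, and that of topological dimension zero, in the separable case, for finite solvable groups~\cite{PRz}.

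Without freeness, the crossed product has ideals which are not determined by the original algebra. We reach them with invariant central sequences. After some preparation in Section~\ref{S_Aut}, we show in Section~\ref{S_Exact} that, for an exact group, such a sequence survives in every quotient of the crossed product if it preserves norms in every quotient of the algebra. Section~\ref{S_Cent} constructs sequences of this kind with infinite multiplicity, and Section~\ref{S_PI} deduces the main theorem. Section~\ref{S_Fin} contains the embedding theorems for hereditary subalgebras, and Section~\ref{S_Perm} their consequences. Nonexact groups are the subject of Section~\ref{S_Nonexact}.

All groups are discrete, ideals are closed and two sided, and tensor products are minimal. We write $\Z_2 = \Z/2\Z$. For an action $\af \colon G \to \Aut(A)$, the fixed point algebra is $A^\af$ and the standard unitaries are $u_g$. For a subgroup $N \subset G$, we let $E_N$ be the standard faithful conditional expectation from $\Cr(G,A,\af)$ onto $\Cr(N,A,\af)$. For $a \in A_+$ set $\Her(a) = \ov{aAa}$. We write $\precsim$ for Cuntz subequivalence, and use Section~2 of~\cite{KR1} freely. In particular, if $a \precsim b$ and $\ep > 0$, there is $y$ with
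\begin{equation}\label{Eq_Cuntz}
y^*y = (a-\ep)_+ \qquad\text{and}\qquad yy^* \in \Her(b).
\end{equation}
Also, $\Her(y^*y) \cong \Her(yy^*)$ for every $y$, by polar decomposition. Numbers of statements in~\cite{PP} refer to the version of August 2013.

\section{Spectrally trivial automorphisms}\label{S_Aut}

In this section we record the alternative between inner and outer behavior which underlies both parts of the paper. As in Definition~1.2 of~\cite{PP}, an automorphism $\ph \in \Aut(A)$ is \emph{spectrally nontrivial} if $\Gamma_{\mathrm{B}}(\ph|_I) \neq \{1\}$ for every nonzero $\ph$-invariant ideal $I$, and \emph{spectrally trivial} otherwise. The Borchers spectrum $\Gamma_{\mathrm{B}}(\ph|_I)$ is the intersection of the spectra $\Sp(\ph|_D)$, taken over the invariant hereditary subalgebras $D$ which generate essential ideals of~$I$.

\begin{dfn}
Let $\ph \in \Aut(A)$ and let $I \subset A$ be an ideal, not necessarily invariant. Then $\ph$ satisfies \emph{Kishimoto's condition on $I$} if for every nonzero hereditary subalgebra $D_0 \subset I$, every $a \in A$, and every $\ep > 0$, there is a nonzero hereditary subalgebra $D \subset D_0$ such that $\|x^* a \ph(x)\| \leq \ep \|x\|^2$ for all $x \in D$.
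\end{dfn}

The local multiplier algebra $M_{\mathrm{loc}}(I)$ is the direct limit of the multiplier algebras of the essential ideals of~$I$. The following lemma collects known facts.

\begin{lem}\label{L_Alt}
Let $\ph \in \Aut(A)$.
\begin{enumerate}
\item\label{L_Alt_K}
If $I$ is an invariant ideal and $\ph|_I$ is spectrally nontrivial, then $\ph$ satisfies Kishimoto's condition on~$I$.
\item\label{L_Alt_Sep}
If $A$ is separable and $\ph$ is spectrally trivial, there is a nonzero invariant ideal $I$ such that $\ph|_I$ is implemented by a unitary in $M_{\mathrm{loc}}(I)$.
\item\label{L_Alt_Fin}
If $\ph$ has finite order and is spectrally trivial, there is a nonzero invariant ideal $I$ such that $\ph|_I$ is implemented by a unitary in $M(I)$.
\end{enumerate}
\end{lem}

\begin{proof}
For~(\ref{L_Alt_K}), regard $a$ as a multiplier of~$I$. Theorem~2.1 of~\cite{Ki2} (see also Theorem~2.10 of~\cite{KM}) gives $y \in (D_0)_+$ with $\|y\| = 1$ and $\|y a \ph(y)\| < \ep/4$. Take $D = \Her((y - \frac12)_+)$. Every $x \in D$ has the form $y x_0$ with $\|x_0\| \leq 2\|x\|$, which gives the estimate.

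For~(\ref{L_Alt_Sep}), Theorem~6.6 of~\cite{OP} (see also Theorems 2.10 and~2.13 of~\cite{KM}) gives a nonzero invariant ideal $I$ and a unitary $w \in M(I)$ with $\|\ph|_I - \Ad(w)\| < 2$. By~\cite{KaR}, $\Ad(w^*) \circ \ph|_I$ is the exponential of a *-derivation of~$I$. Derivations of a separable C*-algebra are inner in its local multiplier algebra~\cite{Pe}.

For~(\ref{L_Alt_Fin}), we may assume $\Gamma_{\mathrm{B}}(\ph) = \{1\}$. Choose a nonzero invariant hereditary subalgebra $D$ for which the finite set $\Sp(\ph|_D)$ is minimal. Let $\lambda \neq 1$, and choose an invariant hereditary subalgebra $D'$, generating an essential ideal, with $\lambda \notin \Sp(\ph|_{D'})$. The nonzero invariant space $\ov{D'AD}$ contains an eigenvector $x$ of~$\ph$. The algebras $\Her(x^*x) \subset D$ and $\Her(xx^*) \subset D'$ are equivariantly isomorphic, so minimality gives $\lambda \notin \Sp(\ph|_D)$. Thus $\ph|_D = \id_D$. It follows that the formula $w(adb) = \ph(a)db$, for $a, b \in A$ and $d \in D$, preserves the inner product $\langle y_1, y_2 \rangle = y_1^* y_2$. It defines a unitary multiplier of the ideal generated by $D$, which implements $\ph$ there.
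\end{proof}

\begin{lem}\label{L_Cut}
Let $\af \colon G \to \Aut(A)$ be an action, $N \subset G$ a subgroup, and $I \subset A$ an ideal on which $\af_g$ satisfies Kishimoto's condition for all $g \notin N$. Let $b \in \Cr(G,A,\af)$, $c \in M(I)_+$, $0 < t < \|c\|$, and $\ep > 0$. Then there is a nonzero hereditary subalgebra $D \subset I$ such that for all $x \in D$,
\[
x^*cx \geq t x^*x \qquad\text{and}\qquad \|x^*(b - E_N(b))x\| \leq \ep\|x\|^2.
\]
\end{lem}

\begin{proof}
Approximate $b - E_N(b)$ to within $\ep/2$ by a finite sum of terms $a_g u_g$ with $g \notin N$. Start with $\ov{(c-t)_+ I (c-t)_+}$, and apply Kishimoto's condition once for each term.
\end{proof}

\section{Using exactness}\label{S_Exact}

The goal of this section is Theorem~\ref{T_Norming}. The plan, to disintegrate a representation and recover its kernel from isotropy groups, is that of the proof of the Effros--Hahn conjecture for amenable groups~\cite{GR}. In place of amenability of the group we use its action on $l^\infty(G)$, as in~\cite{BEW}, and Day's convexity argument, as in~\cite{AD}.

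Throughout the section, $G$ is a countable exact group, $\af \colon G \to \Aut(A)$ is an action, and $B = \Cr(G,A,\af)$. We need the following facts, from Chapters 4, 5, 9, and~10 of~\cite{BO}. Subgroups of $G$ are exact, and reduced crossed products of exact algebras by $G$ are exact. The translation action on $l^\infty(G)$ is amenable: there is a net of finitely supported functions $\mu_i \colon G \to l^\infty(G)_+$ with
\begin{equation}\label{Eq_Amen}
\sum_{s} \mu_i(s) = 1 \qquad\text{and}\qquad
\lim_i \Big\| \sum_{s} | g \cdot \mu_i(s) - \mu_i(gs) | \Big\| = 0 \quad (g \in G).
\end{equation}
Consequently the full and reduced crossed products of $C \otimes l^\infty(G)$ by a diagonal action agree, for any~$C$. Finally, an exact C*-algebra $V$ is locally reflexive, so $(C \otimes V)/(C \otimes V_0) = C \otimes (V/V_0)$ for every ideal $V_0 \subset V$ and every~$C$.

Let $\rho$ be a nondegenerate representation of $B$ on $H$, and set $M = \rho(A)''$. We keep the notation $u_g$ for the unitaries of a covariant representation, and write $\af_g$ for the automorphism $\Ad(u_g)$ of~$M$.

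\begin{lem}\label{L_Extend}
There is a unital representation $\widehat{\rho}$ of $\Cr(G, \, M \otimes l^\infty(G))$ on a Hilbert space $\widehat{H} \supset H$ such that $M$ and $G$ leave $H$ invariant and act on it in the given way. In particular, $\rho$ extends to $\Cr(G,M,\af)$.
\end{lem}

\begin{proof}
Since $B$ is a subalgebra of $\Cr(G, \, A \otimes l^\infty(G))$, the latter has a nondegenerate representation whose restriction to $B$ contains~$\rho$. The central cover $p \in A^{**}$ of $\rho|_A$ is $G$-invariant, so its image commutes with this representation. Cut down by that image. Then $pA^{**} \cong M$ acts covariantly and commutes with $l^\infty(G)$. We get a representation of the full crossed product of $M \otimes l^\infty(G)$, which is the reduced one.
\end{proof}

\begin{dfn}
An \emph{isotropy family} is a family $z = (z_g)_{g \in G}$ of central projections in $M$ such that for all $g, h \in G$,
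\[
z_1 = 1, \qquad z_{g^{-1}} = z_g, \qquad z_g z_h \leq z_{gh}, \qquad\text{and}\qquad \af_h(z_g) = z_{hgh^{-1}}.
\]
\end{dfn}

For each character $t$ of a commutative algebra containing the $z_g$, the set $G_t = \{ g \colon z_g(t) = 1 \}$ is then a subgroup. So the matrix $(z_{r^{-1}s})_{s,r \in G}$ is positive definite. Schur multiplication by it in the regular representation gives a unital completely positive map $E_z$ on $\Cr(G,M,\af)$ with $E_z(x u_g) = z_g x u_g$. If $z$ is the characteristic function of a normal subgroup $N$, then $E_z = E_N$. We apply $E_z$ to elements of $B$ through the canonical map $B \to \Cr(G,M,\af)$.

\begin{prp}\label{P_Isotropy}
Let $z$ be an isotropy family, and let $J \subset B$ be an ideal such that $\rho(E_z(J)) = 0$. Then $\rho(J) = 0$.
\end{prp}

\begin{proof}
We work on the space $\widehat{H}$ of Lemma~\ref{L_Extend}. Set $\bt_g = \Ad(u_g)$ and
\[
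R = \big\{ y \in (M \cup l^\infty(G))' \colon z_g \bt_g(y) = z_g y \text{ for all } g \in G \big\}.
\]
This is a $\bt$-invariant von Neumann algebra which commutes with the range of $\widehat{\rho} \circ E_z$. Its center $Z$ contains every $z_h$, because $z_g z_{ghg^{-1}} = z_g z_h$. Let $\Omega$ be the spectrum of~$Z$. Define a commutative von Neumann algebra by
\[
\EE = \big\{ F \in l^\infty(G,Z) \colon z_g F(gs) = z_g F(s) \text{ for all } g, s \in G \big\}.
\]
The condition says that for $t \in \Omega$, the function $s \mapsto F(s)(t)$ is constant on the cosets $G_t s$. The formula $(gF)(s) = \bt_g(F(g^{-1}s))$ defines an action of $G$ on $l^\infty(G,Z)$ which preserves $\EE$, and $z_g (gF) = z_g F$ for $F \in \EE$.

\textbf{Step 1:} There is an equivariant unital positive $Z$-linear map $P \colon \EE \to Z$.

Let $P(F)$ be the ultraweak limit of $\sum_s \mu_i(s) F(s)$ along a fixed universal subnet. Then $P(F)$ commutes with $M$, $l^\infty(G)$, and~$R$. By~(\ref{Eq_Amen}), $\bt_g(P(F)) = P(gF)$. Hence $z_g \bt_g(P(F)) = z_g P(F)$, and so $P(F) \in Z$.

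\textbf{Step 2:} We replace $P$ by approximately equivariant normal maps.

Let $\mathcal{P}$ be the convex set of finitely supported functions $\nu \colon G \to Z_+$ with sum~$1$, and set $P_\nu(F) = \sum_s \nu(s) F(s)$. We claim that $P$ is a pointwise ultraweak limit of maps~$P_\nu$. Finitely many normal functionals on $Z$ can be written as $\tau(h_j \, \cdot \,)$, with one normal state $\tau$ and with $h_j \in Z$. By $Z$-linearity and the Hahn--Banach Theorem, it therefore suffices to show that $\tau(P(F)) \leq \sup_\nu \tau(P_\nu(F))$ for selfadjoint~$F$. This holds because $P(F) \leq \sup_s F(s)$ in $Z$, while the maximum of finitely many $F(s)$ equals $P_\nu(F)$ for a projection valued~$\nu$.

Fix a unit vector $\xi \in H$, and now let $\tau$ be its vector state. Since $P_{g\nu}(F) = \bt_g(P_\nu(g^{-1}F))$, the claim gives a net along which $\tau \circ (P_\nu - P_{g\nu}) \to 0$ weakly in the predual of $\EE$, for every~$g$. Let $S \subset G$ be finite and let $\ep > 0$. Taking convex combinations, we find $\nu \in \mathcal{P}$ with
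\begin{equation}\label{Eq_Day}
\| \tau \circ (P_\nu - P_{g\nu}) \| < \ep \qquad (g \in S).
\end{equation}

For $t \in \Omega$, let $\nu_t$ be the probability measure on $G_t \backslash G$ obtained by summing $\nu(s)(t)$ over each coset. Order the support of $\nu$, and at each $t$ move the mass of each coset to the first point of the support in that coset. This involves only finitely many of the projections $z_h$, and changes neither $P_\nu$ nor $P_{g\nu}$. So we may assume that, at each $t$, the function $\nu$ charges at most one point of each coset. The same then holds for $g\nu$. Therefore the element
\[
\theta(g) = \sum_{r,s} z_{rs^{-1}} \, \nu(s)^{1/2} (g\nu)(r)^{1/2} \in Z
\]
satisfies $\theta(g)(t) = \langle \nu_t^{1/2}, (g\nu)_t^{1/2} \rangle$, whence $0 \leq 1 - \theta(g)(t) \leq \| \nu_t - (g\nu)_t \|_1$. The right hand side is $(P_\nu - P_{g\nu})(F)(t)$ for the contraction $F \in \EE$ given by
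\[
F(s) = \operatorname{sgn} \Big( \sum_r z_{rs^{-1}} (\nu - g\nu)(r) \Big).
\]
Thus (\ref{Eq_Day}) gives $\| \theta(g)\xi - \xi \|^2 \leq \tau(1 - \theta(g)) < \ep$ for $g \in S$.

\textbf{Step 3:} We conclude.

Define a completely positive map on $\Cr(G,M,\af)$ by
\[
T(c) = \sum_{r,s} \nu(s)^{1/2} u_s \, \widehat{\rho} \big( E_z(u_s^* c u_r) \big) \, u_r^* \nu(r)^{1/2}.
\]
Since $u_s E_z(u_s^* x u_g u_r) u_r^* = z_{grs^{-1}} x u_g$, we have $T(x u_g) = \theta(g) x u_g$. In particular $T$ is unital. It follows that, as $S$ increases and $\ep \to 0$, we get $\langle T(c)\xi, \xi \rangle \to \langle \rho(c)\xi, \xi \rangle$ for every~$c$.

Now let $c \in J$. The operator $\widehat{\rho}(E_z(u_s^* c u_r))$ vanishes on $H$ and commutes with $Z$. So it annihilates $u_r^* \nu(r)^{1/2} \xi = \bt_r^{-1}(\nu(r)^{1/2}) u_r^* \xi$. Thus $T(c)\xi = 0$, and in the limit $\langle \rho(c)\xi, \xi \rangle = 0$. Since $\xi$ was arbitrary, $\rho(c) = 0$.
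\end{proof}

Call a representation of $A$ \emph{homogeneous} if every ideal acts either as zero or nondegenerately.

\begin{lem}\label{L_Homog}
Assume that $A$ is separable and $\rho|_A$ is homogeneous. Let $J \subset B$ be an ideal with $\rho(J) \neq 0$. Then there are $b \in J$ and a nonzero hereditary subalgebra $D \subset \rho(A)$ such that $\|x^* \rho(b) x\| \geq \frac12 \|x\|^2$ for all $x \in D$.
\end{lem}

\begin{proof}
By Lemma~\ref{L_Extend}, we may replace $A$ by $\rho(A)$. Every nonzero ideal $I \subset A$ is then essential, and $M(I) \subset I'' = M$. So $C = M_{\mathrm{loc}}(A)$ is a $G$-invariant subalgebra of~$M$. A nonzero ideal of $C$ meets some $M(I)$, hence contains a nonzero ideal of $A$, hence acts nondegenerately. In particular, $C$ has trivial center.

Let $N$ be the normal subgroup of those $n \in G$ for which $\af_n = \Ad(w_n)$ for a unitary $w_n \in C$; take $w_1 = 1$. By Lemma~\ref{L_Alt}, $\af_g$ satisfies Kishimoto's condition on $A$ for $g \notin N$. By Proposition~\ref{P_Isotropy}, there is $b \in J_+$ with $\rho(E_N(b)) \neq 0$.

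The unitaries $w_n^* u_n \in \Cr(N,C,\af)$ commute with $C$ and form a projective representation of~$N$. Comparing the standard faithful conditional expectations onto $C$, we get $\Cr(N,C,\af) = C \otimes V$, where $V$ is the reduced twisted group algebra generated by these unitaries. The same computation identifies $K(l^2(N)) \otimes V$ with a reduced crossed product of $K(l^2(N))$ by $N$, so $V$ is exact. Therefore $\rho$ factors through $C \otimes \rho(V)$.

The resulting representation of $C \otimes \rho(V)$ is faithful. Otherwise its kernel would contain a nonzero elementary tensor $c_0 \otimes v$, by Kirchberg's Slice Lemma (Lemma~4.1.9 of~\cite{Ro}). Then $v$ would annihilate the ideal of $C$ generated by $c_0$, which acts nondegenerately.

So there is a state $\tau$ on $\rho(V)$ such that $c = (\id \otimes \tau)(\rho(E_N(b)))$ is a nonzero element of $C_+$. Scale $b$ so that $\|c\| = 1$. Choose a nonzero ideal $I \subset A$ and $c' \in M(I)_+$ with $\|c - c'\| < \frac18$. Apply Lemma~\ref{L_Cut} to $b$ and $c'$, with $t = \frac34$ and $\ep = \frac18$. For $x \in D$ we get
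\[
\|x^* \rho(b) x\| \geq \|x^* \rho(E_N(b)) x\| - \tfrac18 \|x\|^2 \geq \|x^* c x\| - \tfrac18 \|x\|^2 \geq \tfrac12 \|x\|^2. \qedhere
\]
\end{proof}

\begin{thm}\label{T_Norming}
Let $\af \colon G \to \Aut(A)$ be an action of a countable exact group on a separable C*-algebra. Let $f_1, f_2, \ldots \in A^\af$ be positive contractions such that
\[
\lim_{k \to \infty} \|f_k a - a f_k\| = 0 \qquad\text{and}\qquad \lim_{k \to \infty} \|\pi(f_k a)\| = \|\pi(a)\|
\]
for every $a \in A$ and every representation $\pi$ of~$A$. Then every $b \in \Cr(G,A,\af)$ lies in the ideal generated by $f_1 b, f_2 b, \ldots$.
\end{thm}

\begin{proof}
Let $\rho$ be a nondegenerate representation of $B$ on a separable Hilbert space~$H$. The sequence $(f_k)$ is central in $B$, so
\[
J = \Big\{ b \in B \colon \lim_{k \to \infty} \|\rho(f_k b)\| = 0 \Big\}
\]
is an ideal. It suffices to show that $\rho(J) = 0$, since we can take $\ker(\rho)$ to be the ideal in the statement.

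First assume that $\rho|_A$ is homogeneous. If $\rho(J) \neq 0$, let $b$ and $D$ be as in Lemma~\ref{L_Homog}. Choose $a \in D_+$ of norm one, and set $x_k = a \rho(f_k) a \in D$. Then $\|x_k\| \geq \|\rho(f_k) a\|^2 \to 1$, while $\rho(b) x_k \to 0$. This is a contradiction.

In general, let $Y$ be the von Neumann algebra generated by the projections onto the spaces $\ov{\rho(I)H}$, for ideals $I \subset A$. It is $G$-invariant and central in~$M$. Let $z_g \in Y$ be the largest projection such that $z_g(\af_g(y) - y) = 0$ for all $y \in Y$. Then $z$ is an isotropy family, and $z_g u_g \in Y'$. Let $\Phi$ be a conditional expectation from $L(H)$ onto $Y'$, which exists because $Y$ is commutative. The relation $u_g y = \af_g(y) u_g$ gives $(\af_g(y) - y)\Phi(u_g) = 0$ for all $y \in Y$. Hence $\Phi(u_g) = z_g \Phi(u_g) = z_g u_g$. Thus $\rho \circ E_z = \Phi \circ \rho$.

Write $H = \int^\oplus H_t$, with $Y$ as the diagonal algebra. Then $\rho|_A = \int^\oplus \pi_t$ and $z_g u_g = \int^\oplus u_{g,t}$. Off a null set, $G_t = \{ g \colon z_g(t) = 1 \}$ is a subgroup, and $\pi_t$ and $(u_{g,t})_{g \in G_t}$ form a nondegenerate covariant representation. For a finite sum $c = \sum_g a_g u_g$, the fiber of $\rho(E_z(c))$ is $\sum_{g \in G_t} \pi_t(a_g) u_{g,t}$, which therefore has norm at most $\|c\|$ almost everywhere. By separability, one null set serves for all such~$c$. So we obtain representations $\rho_t$ of $\Cr(G_t,A,\af)$ with
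\begin{equation}\label{Eq_Disint}
\Phi(\rho(b)) = \rho(E_z(b)) = \int^\oplus \rho_t(E_{G_t}(b)) \qquad (b \in B).
\end{equation}
There is a countable set of ideals of $A$ such that every ideal is the closed sum of some of them. The support projections of their images are in $Y$, so have fibers $0$ or~$1$. Hence almost every $\pi_t$ is homogeneous.

Let $b \in J$. By~(\ref{Eq_Disint}), for almost all $t$ we have $\|\rho_t(f_k E_{G_t}(b))\| \leq \|\rho(f_k b)\|$ for all~$k$. The homogeneous case, applied to $G_t$, gives $\rho_t(E_{G_t}(b)) = 0$. Thus $\rho(E_z(J)) = 0$, and Proposition~\ref{P_Isotropy} gives $\rho(J) = 0$.
\end{proof}

\section{Invariant central sequences}\label{S_Cent}

We now construct elements to which Theorem~\ref{T_Norming} applies. Exactness is not used in this section.

A C*-algebra is \emph{purely infinite} if it has no characters and $a \precsim b$ whenever $a, b$ are positive and $a$ is in the ideal generated by~$b$. This property passes to quotients and hereditary subalgebras~\cite{KR1}. A C*-algebra $A$ is \emph{strongly purely infinite} if for all $a_1, a_2 \in A_+$, $c \in A$, and $\ep > 0$, there are $d_1, d_2 \in A$ with
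\begin{equation}\label{Eq_SPI}
\|d_1^* a_1 d_1 - a_1\| < \ep, \qquad \|d_2^* a_2 d_2 - a_2\| < \ep, \qquad\text{and}\qquad \|d_1^* c d_2\| < \ep.
\end{equation}
Then $A$ is purely infinite, and $d_1$ and $d_2$ can be chosen to be contractions. (See Definition~5.1, Proposition~5.4, Remark~5.10, and Corollary~7.22 of~\cite{KR2}.) So the property passes to ultrapowers. By repeatedly adjoining solutions of~(\ref{Eq_SPI}), we also see that if a countable group acts on $A$, then every separable subset lies in a separable invariant strongly purely infinite subalgebra.

For the rest of the section, $\af$ is an action of a countable group $G$ on a separable strongly purely infinite C*-algebra~$A$. Fix a free ultrafilter $\om$ on $\Z_{>0}$, let $A_\om$ be the ultrapower, and set $F = (A_\om \cap A')^\af$. We use the standard diagonal argument (Lemma~3.1 of~\cite{KR3}): countably many equations for countably many contractions in $A_\om$, which may involve the $\af_g$ and functional calculus, have an exact solution if any finitely many of them have arbitrarily good approximate solutions.

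\begin{dfn}
Let $D$ be a C*-algebra containing~$A$. A positive contraction $e \in D \cap A'$ \emph{norms $A$ in $D$} if $\|\pi(ea)\| = \|\pi(a)\|$ for every $a \in A$ and every representation $\pi$ of~$D$.
\end{dfn}

\begin{lem}\label{L_Separate}
For every $m \in \Z_{>0}$ there are orthogonal positive contractions $e_1, \ldots, e_m \in F$, each of which norms $A$ in $A_\om$.
\end{lem}

\begin{proof}
Let $a_1, a_2, \ldots$ be dense in $A_+$, and let $A^+$ be the unitization. We claim that there are contractions $d_{l,i} \in A_\om$, for $1 \leq l \leq m$ and $i \geq 1$, such that
\[
d_{l,i}^* a_i d_{l,i} = a_i \qquad\text{and}\qquad d_{k,i}^* \, c \, \af_g(d_{l,j}) = 0 \quad (k \neq l, \ c \in A^+, \ g \in G).
\]
It suffices to satisfy finitely many of these approximately in~$A$. Start with elements of an approximate identity, and treat the equations of the second kind one at a time. For the one displayed, choose contractions $s_1, s_2$ as in~(\ref{Eq_SPI}) for $a_i$, $\af_g(a_j)$, and $d_{k,i}^* c \af_g(d_{l,j})$. Replace $d_{k,i}$ by $d_{k,i} s_1$ and $d_{l,j}$ by $d_{l,j} \af_g^{-1}(s_2)$. Errors of the first kind increase by arbitrarily little, and errors of the second kind do not increase. The claim follows.

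Let $D_l$ be the C*-algebra generated by all $c \af_g(d_{l,i} d_{l,i}^*) c'$, with $c, c' \in A^+$, $g \in G$, and $i \geq 1$. These algebras are orthogonal, and $D_l$ is an invariant ideal in $C^*(A, D_l)$. It has an approximate identity which is quasicentral and approximately invariant (Lemma~1.4 of~\cite{Ka}). The diagonal argument now gives orthogonal positive contractions $e_l \in F$ with $e_l d_{l,i} = d_{l,i}$ for all~$i$. So $d_{l,i}^* e_l a_i e_l d_{l,i} = a_i$. Therefore $\|\pi(e_l a e_l)\| \geq \|\pi(a)\|$ for all $a \in A_+$ and all representations $\pi$ of $A_\om$, which implies the conclusion.
\end{proof}

Set $CM_n = C_0((0,1]) \otimes M_n$, let $\iota$ be the identity function on $(0,1]$, and let $e_{i,j}$ be the matrix units. The algebra $CM_n$ is projective~\cite{Lo}. By Glimm's Lemma (Proposition~4.10 of~\cite{KR1}), it has a nonzero homomorphism to any C*-algebra with an irreducible representation of dimension at least~$n$.

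Given $n \geq 2$, $\ep > 0$, and finite sets $S \subset G$ and $X \subset A$, call an $n$-tuple of contractions $x_1, \ldots, x_n \in A_\om$ \emph{admissible} if
\[
\|x_i^* x_j - \delta_{i,j} x_1^* x_1\| < \ep, \qquad \|[x_i, c]\| < \ep, \qquad\text{and}\qquad \|\af_g(x_i) - x_i\| < \ep
\]
for all $i$ and $j$, all $c \in X$, and all $g \in S$. The next lemma is an equivariant relative of constructions in \cite{KOS} and~\cite{AK}.

\begin{lem}\label{L_Local}
Let $\pi$ be an irreducible representation of $A$ on $H$, let $a \in A_+$, and let $0 \leq t < \|\pi(a)\|$. For any $n$, $\ep$, $S$, and $X$, there is an admissible $n$-tuple in $A$ with $\|\pi(x_1^* a x_1)\| > t$.
\end{lem}

\begin{proof}
Choose $t'$ with $t < t' < \|\pi(a)\|$, and set $a_0 = (a - t')_+$. Let $\pi_\om \colon A_\om \to L(H)_\om$ be induced by $\pi$, and let $J$ be the ideal $\{ y \in F \colon \pi_\om(y a_0) = 0 \}$ of~$F$. We claim that $F/J$ has an irreducible representation of dimension at least~$n$.

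Given the claim, Glimm's Lemma, a reparametrization of the cone, and projectivity yield $\gm \colon CM_n \to F$ with $\|\gm(\iota \otimes e_{1,1}) + J\| = 1$. Set $x_i = \gm(\iota \otimes e_{i,1})$. Then $\pi_\om((x_1^* x_1 - s)_+ a_0) \neq 0$ for all $s \in (0,1)$, so $\|\pi_\om(x_1^* a x_1)\| \geq t'$. Suitable terms of representing sequences for the $x_i$ prove the lemma.

To prove the claim, choose a multilinear noncommutative polynomial $p$ which vanishes on $M_{n-1}$, and a tuple $m = (m_1, \ldots, m_r)$ of contractions in $M_n$ with $p(m) \neq 0$ (Section~3.6 of~\cite{Dx}). Set $\eta = \frac12 \|p(m)\| \, \|\pi(a_0)\|$. It is enough to show that $p$ does not vanish on $F/J$. For this it suffices to find, for arbitrary $\ep$, $S$, and $X$, elements $y_1, \ldots, y_r \in A$ with $\|\pi(p(y_1, \ldots, y_r) a_0)\| > \eta$ which lie in the unit ball for the norm
\begin{equation}\label{Eq_Norm}
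\|y\|' = \max \Big( \|y\|, \ \ep^{-1} \max_{c \in X} \|[y,c]\|, \ \ep^{-1} \max_{g \in S} \|\af_g(y) - y\| \Big).
\end{equation}

Let $q \in A^{**}$ be the central cover of $\pi$, so that $qA^{**} = L(H)$, and let $G_q$ be its stabilizer. Distinct translates of $q$ are orthogonal. For $h \in G_q$, choose a unitary $U_h$ implementing $\af_h$ on $L(H)$. Let $C \subset L(H)$ be the separable unital C*-algebra generated by $\pi(A)$ and the~$U_h$. Let $\sigma$ be a unital representation of $C$ on a separable Hilbert space, with kernel $C \cap K(H)$. Since $A$ is purely infinite, $\pi(A) \cap K(H) = 0$, so $\sigma$ is isometric on $\pi(A)$. By Voiculescu's Theorem, there are unitaries $W_k$ with $W_k c W_k^* \to c \oplus (\sigma(c) \otimes 1_n)$ in norm for all $c \in C$. The contractions $T_{j,k} = W_k^* (0 \oplus (1 \otimes m_j)) W_k$ asymptotically commute with $C$, and
\[
\lim_{k \to \infty} \| p(T_{1,k}, \ldots, T_{r,k}) \pi(a_0) \| = 2\eta.
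\]

Choose a finitely supported function $\chi \colon G/G_q \to [0,1]$ with $\chi(G_q) = 1$ which changes by at most $\ep/2$ under translation by elements of~$S$. (Let it decrease linearly with the distance from $G_q$ in the Schreier graph of~$S$.) Let $\Lambda$ be a set of left coset representatives containing $1$, and set
\[
\widetilde{T}_{j,k} = \sum_{s \in \Lambda} \chi(sG_q) \af_s(T_{j,k}) \in A^{**}.
\]
The component of $[\widetilde{T}_{j,k}, c]$ under $\af_s(q)$ has norm $\chi(sG_q) \|[T_{j,k}, \pi(\af_s^{-1}(c))]\|$. If $g \in S$ and $gs = s'h$, with $s, s' \in \Lambda$ and $h \in G_q$, then the component of $\af_g(\widetilde{T}_{j,k}) - \widetilde{T}_{j,k}$ under $\af_{s'}(q)$ has norm at most $\ep/2 + \|[U_h, T_{j,k}]\|$. Only finitely many components can be nonzero. So $\|\widetilde{T}_{j,k}\|' \leq 1$ for large~$k$.

The norm~(\ref{Eq_Norm}) comes from a linear embedding of $A$ in a finite direct sum of copies of $A$, so its second dual norm is given by the same formula. By Goldstine's Theorem and convexity, for large $k$ each $T_{j,k}$ is a strong operator limit of operators $\pi(y)$ with $y \in A$ and $\|y\|' \leq 1$. Multiplication is strongly continuous on bounded sets, and the norm is strongly lower semicontinuous. This gives $y_1, \ldots, y_r$.
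\end{proof}

\begin{prp}\label{P_Global}
There are a separable invariant strongly purely infinite subalgebra $A_1 \subset A_\om$ containing $A$, and contractions $f, x_1, x_2, \ldots \in A_1 \cap F$, such that $x_i^* x_j = \delta_{i,j} f$ for all $i$ and $j$, and such that $f$ norms $A$ in~$A_1$.
\end{prp}

\begin{proof}
Let $X_0$ be a countable dense set of positive contractions in~$A$. We seek contractions $x_i \in F$ with $x_i^* x_j = \delta_{i,j} x_1^* x_1$ and, for each $a \in X_0$ and each pair of rational numbers $0 < s < t$, a contraction $y = y_{a,s,t} \in A_\om$ with
\begin{equation}\label{Eq_Witness}
y^* y = (a - t)_+ \qquad\text{and}\qquad y^* (x_1^* a x_1 - s) y \geq 0.
\end{equation}
Suppose these have been found. Set $f = x_1^* x_1$, and take $A_1$ to contain all of them. If $\pi$ is a representation of $A_1$ and $\|\pi(a)\| > t$, then $\pi(y) \neq 0$, so $\|\pi(fa)\| \geq s$. It follows that $f$ norms $A$ in~$A_1$.

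By the diagonal argument, it suffices to find, for any $n$, $\ep$, $S$, and finite $X \subset X_0$, an admissible $n$-tuple in $A_\om$ for which (\ref{Eq_Witness}) is solvable whenever $a \in X$ and $t > s + 2\ep$.

For $a \in X$ and each positive multiple $\lambda \leq 1$ of $\ep$, the set of $\pi \in \widehat{A}$ with $\|\pi(a)\| \geq \lambda$ is compact. By Lemma~\ref{L_Local}, it is covered by the open sets $\{ \pi \colon \|\pi(x_1^* a x_1)\| > \lambda - \ep \}$ coming from admissible tuples in~$A$. (See Section~3.3 of~\cite{Dx}.) So there are finitely many admissible tuples $x^{(1)}, \ldots, x^{(m)}$ in $A$ such that
\[
\max_l \big\| \pi \big( (x_1^{(l)})^* a x_1^{(l)} \big) \big\| \geq \|\pi(a)\| - 2\ep
\]
for all $a \in X$ and all irreducible $\pi$, and hence for all representations $\pi$ of~$A$.

Take $e_1, \ldots, e_m$ from Lemma~\ref{L_Separate}, and set $x_i = \sum_l e_l x_i^{(l)}$. Since the $e_l$ are orthogonal, invariant, and commute with $A$, this tuple is admissible. Let $a \in X$ and set $c = x_1^* a x_1$. Since each $e_l$ norms $A$, we have $\|\pi(c)\| \geq \|\pi(a)\| - 2\ep$ for every representation $\pi$ of~$A_\om$. So $(a - s - 2\ep)_+$ is in the ideal of $A_\om$ generated by $(c - s)_+$. As $A_\om$ is purely infinite, $(a - s - 2\ep)_+ \precsim (c - s)_+$. For $t > s + 2\ep$, (\ref{Eq_Cuntz}) gives $y$ with $y^*y = (a - t)_+$ and $yy^* \in \Her((c - s)_+)$. This $y$ satisfies~(\ref{Eq_Witness}).
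\end{proof}

\section{Pure infiniteness}\label{S_PI}

We will apply Proposition~\ref{P_Global} repeatedly, and we need to merge the commuting cones which result. The device is known; compare Section~7 of~\cite{KR3}.

\begin{lem}\label{L_Merge}
Let $D$ be a C*-algebra generated by the commuting ranges of homomorphisms $\gm_1, \ldots, \gm_m \colon CM_n \to D$. Then there is a homomorphism $\gm \colon CM_n \to D$ such that $\gm_k(\iota \otimes e_{1,1}) \precsim \gm(\iota \otimes e_{1,1})$ for all~$k$.
\end{lem}

\begin{proof}
By induction we may take $m = 2$. We may also take $D$ to be universal. It then consists of the continuous functions $d \colon [0,1]^2 \to M_n \otimes M_n$ with $d(s,0) \in M_n \otimes 1$, $d(0,t) \in 1 \otimes M_n$, and $d(0,0) = 0$. Let $(w_\lambda)_{\lambda \in [0,1]}$ be a path of unitaries in $M_n \otimes M_n$ from $1$ to the tensor flip, and write $w = w_{t/(s+t)}$. Define
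\[
\gm(y)(s,t) = w \big( y(\max(s,t)) \otimes 1 \big) w^*.
\]
The functions $v_1 = s^{1/2} w (e_{1,1} \otimes 1)$ and $v_2 = t^{1/2} w w_1^* (1 \otimes e_{1,1})$ are in $D$. They satisfy $v_k^* v_k = \gm_k(\iota \otimes e_{1,1})$ and $v_k v_k^* \leq \gm(\iota \otimes e_{1,1})$.
\end{proof}

\begin{thm}\label{T_Main}
Let $\af \colon G \to \Aut(A)$ be any action of an exact discrete group $G$ on a strongly purely infinite C*-algebra~$A$. Then $\Cr(G,A,\af)$ is strongly purely infinite.
\end{thm}

\begin{proof}
Let $b_1, b_2, c \in \Cr(G,A,\af)$ with $b_1, b_2 \geq 0$, and let $\ep > 0$. Passing to a subgroup and a subalgebra, we may assume that $G$ is countable and $A$ is separable.

Starting with $A_0 = A$, use Proposition~\ref{P_Global} inductively. We get separable strongly purely infinite $G$-algebras $A_k$ with $A_{k-1} \subset A_k \subset (A_{k-1})_\om$, and invariant contractions $f_k, x_{k,1}, x_{k,2}, \ldots \in A_k \cap A_{k-1}'$, such that $x_{k,i}^* x_{k,j} = \delta_{i,j} f_k$ and $f_k$ norms $A_{k-1}$ in~$A_k$. Set $B_k = \Cr(G,A_k,\af)$.

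The sequence $(f_k)$ satisfies the hypotheses of Theorem~\ref{T_Norming} in $\varinjlim A_k$, whose reduced crossed product is $\varinjlim B_k$. So $b_i$ is in the ideal of $\varinjlim B_k$ generated by the positive elements $f_k b_i$. Hence there are $m$, $r$, and indices $k(i,j) \leq m$ such that, in matrices over $B_m$,
\begin{equation}\label{Eq_Sum}
(b_i - \ep)_+ \precsim \bigoplus_{j=1}^r f_{k(i,j)} b_i \qquad (i = 1, 2).
\end{equation}

Set $n = 2r$. For each $k$ there is a homomorphism $\gm_k \colon CM_n \to A_k^\af$ with $\gm_k(\iota \otimes e_{i,j}) = x_{k,i} x_{k,j}^*$. Their ranges commute with each other and with $B_0$. By Lemma~\ref{L_Merge}, there is $\gm \colon CM_n \to B_m \cap B_0'$ such that $f_k \precsim \gm(\iota \otimes e_{1,1})$ in $B_m \cap B_0'$ for all $k \leq m$. Set
\[
h_1 = \sum_{j=1}^{r} \gm(\iota \otimes e_{j,j}) \qquad\text{and}\qquad h_2 = \sum_{j=r+1}^{2r} \gm(\iota \otimes e_{j,j}).
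\]
Then (\ref{Eq_Sum}) gives $(b_i - \ep)_+ \precsim h_i b_i$. Choose $y_i \in B_m$ with $\|y_i^* h_i b_i y_i - b_i\| < 2\ep$, and set $d_i = h_i^{1/2} y_i$. Since $h_1 h_2 = 0$ and both commute with $c$, we get $d_1^* c d_2 = 0$. So (\ref{Eq_SPI}) holds in $B_m$ for $b_1$, $b_2$, $c$, and~$2\ep$.

It remains to descend to $B_0$. The reduced crossed product of $l^\infty(\Z_{>0}, A_{k-1})$ maps canonically to $(B_{k-1})_\om$. Since $G$ is exact, this map factors through $\Cr(G, (A_{k-1})_\om, \af)$. Restricting, we get a homomorphism $B_k \to (B_{k-1})_\om$ which is the diagonal map on $B_{k-1}$. Thus a solution of the strict inequalities~(\ref{Eq_SPI}) in $B_k$ gives one in $B_{k-1}$. After $m$ steps we have one in~$B_0$.
\end{proof}

\begin{cor}\label{C_PI}
Let $\af \colon G \to \Aut(A)$ be any action of an exact discrete group on a purely infinite C*-algebra. Then $\Cr(G,A,\af)$ is purely infinite. If $G$ is finite, so is~$A^\af$.
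\end{cor}

\begin{proof}
Every nonzero positive element of $A$ is properly infinite (Theorem~4.16 of~\cite{KR1}). By~\cite{OA}, every C*-algebra with this property is strongly purely infinite. So Theorem~\ref{T_Main} applies. For finite $G$, the algebra $A^\af$ is isomorphic to a corner of the crossed product.
\end{proof}

\section{Spectral freeness outside a finite subgroup}\label{S_Fin}

The properties studied in~\cite{PP} mostly require projections, so some outerness is needed when the group is infinite. The following condition includes both kinds of action considered there.

\begin{dfn}\label{D_Almost}
An action $\af \colon G \to \Aut(A)$ is \emph{almost spectrally nontrivial} if there is a finite subgroup $G_0 \subset G$ such that $\af_g$ is spectrally nontrivial for all $g \notin G_0$. It is \emph{almost spectrally free} if the induced action on every nonzero invariant quotient is almost spectrally nontrivial. The subgroup may depend on the quotient.
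\end{dfn}

Spectral freeness is the case $G_0 = \{1\}$. Recall that $\af$ is \emph{exact} if $\Cr(G,A,\af) / \Cr(G,I,\af) = \Cr(G,A/I,\af)$ for every invariant ideal~$I$. Every action of a finite group is exact and almost spectrally free.

\begin{lem}\label{L_Top}
Let a finite group $G$ act on a topological space, and let $U$ be a nonempty locally closed subset. Then there are a subgroup $H \subset G$ and a nonempty $H$-invariant relatively open set $V \subset U$ such that:
\begin{enumerate}
\item\label{L_Top_1}
$V \cap g\ov{V} = \varnothing$ for all $g \notin H$.
\item\label{L_Top_2}
If $W \subset V$ is nonempty and relatively open, then $\ov{W}$ is $H$-invariant, and $W$ contains a nonempty $H$-invariant relatively open set.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a nonempty relatively open $V \subset U$ for which $H = \{ g \colon V \cap g\ov{V} \neq \varnothing \}$ is minimal. Let $h \in H$ and let $W \subset V$ be relatively open. The set $W_0 = W \setminus h\ov{W}$ satisfies $W_0 \cap h\ov{W_0} = \varnothing$, so it is empty by minimality. Thus $\ov{W} \subset h\ov{W}$, and equality holds because $h$ has finite order. In particular, $H$ is the stabilizer of~$\ov{V}$. Moreover, each $hW$ is open and dense in $\ov{W}$, and hence so is $\bigcap_{h \in H} hW$. Replace $V$ by $\bigcap_{h \in H} hV$.
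\end{proof}

\begin{lem}\label{L_Structure}
Let $\af \colon G \to \Aut(A)$ be almost spectrally nontrivial. Every nonzero ideal of $A$ contains a nonzero ideal $I$ for which there are a finite subgroup $N \subset G$ and a finite dimensional C*-algebra $R$ such that:
\begin{enumerate}
\item\label{L_Structure_1}
$\af_g$ satisfies Kishimoto's condition on $I$ for all $g \notin N$.
\item\label{L_Structure_2}
$I$ is $N$-invariant, and $C^*(N,I,\af) \cong I \otimes R$, with $x \in I$ corresponding to $x \otimes 1$.
\end{enumerate}
Both properties pass to nonzero ideals contained in~$I$.
\end{lem}

\begin{proof}
Let $G_0$ be as in Definition~\ref{D_Almost}. Apply Lemma~\ref{L_Top} to $G_0$ and the open subset of $\Prim(A)$ belonging to the given ideal. Let $I$ be the ideal belonging to~$V$. Replace it by a nonzero $H$-invariant subideal for which the group $N = \{ h \in H \colon \af_h|_I \text{ is inner} \}$ is as large as possible. By Lemma \ref{L_Alt}(\ref{L_Alt_Fin}) and Lemma \ref{L_Top}(\ref{L_Top_2}), $\af_h|_I$ is spectrally nontrivial for $h \in H \setminus N$. For $g \in G_0 \setminus H$ we have $I \cap \af_g(I) = 0$, which makes Kishimoto's condition trivial. For all other $g \notin N$, Lemma \ref{L_Alt}(\ref{L_Alt_K}) applies. This proves~(\ref{L_Structure_1}).

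For $n \in N$ choose a unitary $w_n \in M(I)$ implementing $\af_n|_I$, with $w_1 = 1$. All ideals in $I$ are $N$-invariant, so we may shrink $I$ freely. The central unitaries $\sigma(m,n) = w_m w_n w_{mn}^*$ are continuous functions on $\Prim(I)$. Set $k = \operatorname{card}(N)$ and $\lambda(m) = \prod_{n \in N} \sigma(m,n)$. The cocycle identity gives $\sigma(m,n)^k = \lambda(m) \lambda(n) \lambda(mn)^{-1}$. Shrink $I$ so that each $\lambda(n)$ has a continuous $k$-th root (taken to be $1$ for $n = 1$), and divide $w_n$ by this root. Now $\sigma^k = 1$, so after shrinking again $\sigma$ is scalar valued. The elements $w_n^* u_n$ then commute with $I$ and span a finite dimensional C*-algebra $R$ satisfying~(\ref{L_Structure_2}).
\end{proof}

For finite groups, part~(\ref{T_Embed_1}) of the next theorem is Conjecture~4.1 of~\cite{PP}.

\begin{thm}\label{T_Embed}
Let $\af \colon G \to \Aut(A)$ be an action, and set $B = \Cr(G,A,\af)$.
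\begin{enumerate}
\item\label{T_Embed_1}
If $\af$ is almost spectrally nontrivial, then every nonzero hereditary subalgebra of $B$ contains an isomorphic copy of a nonzero hereditary subalgebra of~$A$.
\item\label{T_Embed_2}
If $\af$ is exact and almost spectrally free, then every nonzero hereditary subalgebra of a quotient of $B$ contains an isomorphic copy of a nonzero hereditary subalgebra of a quotient of~$A$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $J \subset B$ be an ideal, with $J = 0$ in~(\ref{T_Embed_1}), and let $b \in B_+ \setminus J$. We need an embedding in $\Her(b + J)$. We first find $I$, $N$, and $R$ as in Lemma~\ref{L_Structure}, a minimal projection $q \in R$, $x \in I$, and $g \in G$, such that $a \mapsto a \otimes q + J$ is injective on $I$ and
\[
y = (x \otimes q) u_g b u_g^* (x \otimes q)^* \neq 0.
\]
Below, $q_1, \ldots, q_r$ are minimal projections in $R$ with sum~$1$, and $q$ will be one of them.

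In case~(\ref{T_Embed_1}), take $I$ inside the ideal generated by $E_{\{1\}}(b)$. Then $x E_{\{1\}}(b) x^* \neq 0$ for some $x \in I$. So $x b^{1/2} \neq 0$, and we can take $g = 1$.

In case~(\ref{T_Embed_2}), let $L$ be the ideal generated by $b$, and replace $J$ by $\{ d \in B \colon dL \subset J \}$. This changes neither $L \cap J$ nor the isomorphism class of $\Her(b + J)$, and now $dL \subset J$ implies $d \in J$. By exactness, we may replace $A$ by $A/(A \cap J)$, and so assume $A \cap J = 0$. Take any $I$ as in Lemma~\ref{L_Structure}. Shrink it so that each of the ideals $\{ a \in I \colon a \otimes q_j \in J \}$ is $0$ or~$I$. Since $I \not\subset J$, we have $IBb \not\subset J$. So $(x \otimes q) u_g b^{1/2} \notin J$ for some $x$, $q$, and~$g$. In particular $x \otimes q \notin J$, which gives the required injectivity.

In both cases, $E_N(y) \in I \otimes qRq$. So $E_N(y) = c \otimes q$ with $c \in I_+$, and $c \neq 0$ because $E_N$ is faithful. We may assume $\|c\| = 1$. Lemma~\ref{L_Cut} gives $d \in I$ with
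\[
\|d^* c d\| \geq \tfrac34 \qquad\text{and}\qquad \|d^* y d - d^* c d \otimes q\| < \tfrac14.
\]
Then $(d^* c d - \frac14)_+ \otimes q \precsim b$. Set $a = (d^* c d - \frac12)_+$, which is nonzero. By~(\ref{Eq_Cuntz}), $\Her(a \otimes q + J)$ embeds in $\Her(b + J)$. It contains the image of $\ov{aAa} \otimes q$, which is isomorphic to $\ov{aAa}$.
\end{proof}

There is a companion result for fixed point algebras. For $\Z_2$ it is proved in Section~4 of~\cite{PP}, by a different method.

\begin{thm}\label{T_Fixed}
Let $\af \colon G \to \Aut(A)$ be an action of a finite group. Every nonzero hereditary subalgebra $D$ of $A$ (respectively, of a quotient of $A$) contains an isomorphic copy of a nonzero hereditary subalgebra of $A^\af$ (respectively, of a quotient of~$A^\af$).
\end{thm}

\begin{proof}
For a locally closed set $W \subset \Prim(A)$, let $A(W)$ be the corresponding subquotient. Then $D$ is full in some $A(U)$, with $U$ open in the first case. Let $V$ and $H$ be as in Lemma~\ref{L_Top}. By Lemma \ref{L_Top}(\ref{L_Top_1}), $V$ is open in $G\ov{V}$. So $A(GV)$ is an invariant subquotient, equal to the direct sum of the algebras $A(gV)$ for $gH \in G/H$. Its fixed point algebra is isomorphic to that of $H$ on $A(V)$. It is also an ideal in a quotient of $A^\af$, and an ideal in $A^\af$ if $U$ is open. We may therefore replace $A$, $G$, and $D$ by $A(V)$, $H$, and $D \cap A(V)$. Now every nonzero ideal contains a nonzero invariant ideal, and closures of open subsets of $\Prim(A)$ are invariant. Set $n = \operatorname{card}(G)$.

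\textbf{Case 1:} $D$ has an irreducible representation of dimension at least~$n$.

Glimm's Lemma gives nonzero $d, d' \in D_+$ with $d \otimes 1_n \precsim d'$. Let $I$ be a nonzero invariant ideal contained in the ideal generated by~$d$. If $a \in I_+$ is nonzero and $g \in G$, there is $x \in A$ with $y = d^{1/2} x \af_g(a)^{1/2} \neq 0$. Then $a' = \af_g^{-1}(y^*y)$ is a nonzero element of $I_+$ with $a' \precsim a$ and $\af_g(a') \precsim d$. After $n$ such steps, we have a nonzero $a \in I_+$ with $\af_g(a) \precsim d$ for all~$g$. So $c = \sum_g \af_g(a)$ is invariant and $c \precsim d'$. For $0 < \ep < \|c\|$, the hereditary subalgebra of $A^\af$ generated by $(c - \ep)_+$ embeds in $D$, by~(\ref{Eq_Cuntz}).

\textbf{Case 2:} All irreducible representations of $D$ have dimension less than~$n$.

Then $D$ has a nonzero commutative hereditary subalgebra. Passing to an invariant ideal inside the ideal it generates, we may assume that $D \cong C_0(X)$ is full in~$A$. So $A$ has continuous trace and spectrum~$X$. Since $X$ is Hausdorff and closures of open sets are invariant, $G$ acts trivially on~$X$. Thus $A^\af$ is a $C_0(X)$-submodule.

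Let $a \in (A^\af)_+$, let $x \in X$, and let $e$ be the spectral projection for a nonzero eigenvalue of the compact operator $a(x)$. Functional calculus gives $p \in (A^\af)_+$ with $p(x) = e$ whose values on some open neighborhood $W$ of $x$ are projections of constant rank. Among all pairs $(p,W)$ obtained in this way, choose one of least rank. Then for $a \in (A^\af)_+$ and $x \in W$, the operator $(pap)(x)$ is a multiple of $p(x)$, since otherwise it would yield a pair of smaller rank. So $C_0(W) p$ is a hereditary subalgebra of~$A^\af$. It is isomorphic to $C_0(W) \subset D$.
\end{proof}

\section{Properties of hereditary subalgebras and the ideal property}\label{S_Perm}

We use the language of Definitions 5.1 and~5.2 of~\cite{PP}. A class $\CC$ of C*-algebras is \emph{upwards directed} if it contains every algebra in which one of its members embeds. An algebra is \emph{hereditarily in $\CC$} if its nonzero hereditary subalgebras are all in $\CC$, and \emph{residually hereditarily in $\CC$} if this holds for all its quotients.

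\begin{thm}\label{T_Perm}
Let $\CC$ be upwards directed, and let $\af \colon G \to \Aut(A)$ be an action.
\begin{enumerate}
\item
If $\af$ is almost spectrally nontrivial and $A$ is hereditarily in $\CC$, then so is $\Cr(G,A,\af)$.
\item
If $\af$ is exact and almost spectrally free, and $A$ is residually hereditarily in $\CC$, then so is $\Cr(G,A,\af)$.
\item
If $G$ is finite, and one of $A$, $C^*(G,A,\af)$, and $A^\af$ is (residually) hereditarily in $\CC$, then all three are.
\end{enumerate}
\end{thm}

\begin{proof}
The first two parts follow from Theorem~\ref{T_Embed}. For finite $G$, they let us pass from $A$ to the crossed product. We pass from there to its corner $A^\af$ by Proposition~5.9 of~\cite{PP}, and from $A^\af$ to $A$ by Theorem~\ref{T_Fixed}.
\end{proof}

\begin{cor}\label{C_List}
Each property below passes to reduced crossed products by exact almost spectrally free actions. For an action of a finite group, each holds for all or none of the algebra, the crossed product, and the fixed point algebra.
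\begin{enumerate}
\item
Residual~(SP).
\item
The weak ideal property.
\item
Residual hereditary infiniteness, and residual hereditary proper infiniteness.
\item
Pure infiniteness together with the ideal property.
\item
Topological dimension zero, for separable algebras and countable groups.
\end{enumerate}
\end{cor}

\begin{proof}
Each means being residually hereditarily in an upwards directed class. In order, the conditions on a member $D$ of the class are: $D$ has a nonzero projection; $K \otimes D$ has one; $D$ has an infinite, or properly infinite, positive element; $D$ has an infinite projection; $\OO_2 \otimes D$ has a nonzero projection. See Sections 6--8 of~\cite{PP}, and~\cite{PP2} for the last.
\end{proof}

In particular, Question~8.11 of~\cite{PP} has a positive answer for the weak ideal property. The ideal property itself, that every ideal be generated by its projections, cannot be added to the list. It was known not to pass to fixed point algebras (Example~2.7 of~\cite{PP0}). Like the example for real rank zero in~\cite{PP2}, ours uses the exponential map.

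\begin{exa}\label{E_IP}
There is an action of $\Z_2$ on a separable unital nuclear C*-algebra $A$ with the ideal property whose crossed product does not have the ideal property.

Let $P$ be an irrational rotation algebra, with standard generators $u$ and $v$, and let $\bt$ be the automorphism with $\bt(u) = u^*$ and $\bt(v) = v^*$. The hereditary subalgebra $I = \ov{(1-u) P (1-u)^*}$ is invariant and simple, and has real rank zero~\cite{EE}. Also $K_1(I) \cong K_1(P)$ is free on $[u]$ and $[v]$. Since $\bt$ acts on this group as $-1$, it is outer on~$I$.

The embedding $C_0((0,1)) \to I$ which sends $e^{2\pi i t} - 1$ to $u - 1$ is nondegenerate. It therefore gives $h \in M(I)$ with $0 \leq h \leq 1$, $e^{2\pi i h} - 1 = u - 1$, and $\bt(h) = 1 - h$. Set $D = I + C^*(1,h) \subset M(I)$. Then $D/I \cong \C \oplus \C$, and $\bt$ exchanges the summands. Set $A = C^*(\Z_2, D, \bt)$. The ideal $C^*(\Z_2, I, \bt)$ is essential, is simple by~\cite{Ki1}, and contains nonzero projections. The quotient is $M_2$. So $A$ has no other nontrivial ideal, and has the ideal property.

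By Takai duality, the crossed product of $A$ by the dual action is $M_2(D)$. Consider the ideal $J = I + \C h$ of~$D$. The exponential map $K_0(J/I) \to K_1(I)$ sends the generator to $\pm[u]$, so is injective. Hence every projection in $M_2(J)$ lies in $M_2(I)$. Thus $M_2(J)$ is not generated by its projections.
\end{exa}

\section{Nonexact groups}\label{S_Nonexact}

We finish by showing what goes wrong without exactness. We use ghost operators, as in \cite{HLS} and~\cite{RW}, together with an action for which they annihilate the generators of a Cuntz algebra.

Let $G$ be an infinite group. Let $\OO$ be the Cuntz algebra generated by isometries $s_k$, for $k \in G$, with orthogonal ranges, and set $\bt_g(s_k) = s_{gk}$. Let $B$ be the reduced crossed product of $\OO \otimes l^\infty(G)$ by the diagonal action. Set $\mathcal{K} = K(l^2(G)) \otimes \OO$. The regular representation induced from evaluation at $1 \in G$ is a homomorphism $\pi \colon B \to M(\mathcal{K})$. It sends $a \otimes f$ to the diagonal matrix with entries $f(g) \bt_g^{-1}(a)$, and $u_h$ to left translation by~$h$. Its range contains the uniform Roe algebra $C^*_{\mathrm{u}}(G) \subset L(l^2(G))$, which is generated by $l^\infty(G)$ and the translations.

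\begin{lem}\label{L_Ghost}
Let $X_1, X_2, \ldots \subset G$ be disjoint finite sets such that for each $h \in G$, we have $hX_m \cap X_n = \varnothing$ for all but finitely many pairs $m \neq n$. Let $T = \bigoplus_n T_n$ be a bounded positive operator, with $T_n \in L(l^2(X_n))$, whose diagonal entries vanish at infinity. Then
\[
T \pi(B) T \subset \mathcal{K} + \prod_n T_n L(l^2(X_n)) T_n.
\]
\end{lem}

\begin{proof}
The $(g,h)$ entry of $\pi(s_k)^* T^2 \pi(s_k)$ is $(T^2)_{g,h} s_{g^{-1}k}^* s_{h^{-1}k} = \delta_{g,h} (T^2)_{g,g}$. Since $(T^2)_{g,g} \leq \|T\| T_{g,g}$, we get $T \pi(s_k) \in \mathcal{K}$. Now $B$ is the closed span of the elements $s_k b$ and $b s_k^*$, for $b \in B$, and $f u_h$, for $f \in l^\infty(G)$. The first two kinds contribute elements of~$\mathcal{K}$. For the third, $T \pi(f u_h) T$ has only finitely many nonzero off diagonal blocks.
\end{proof}

\begin{exa}\label{E_Nonexact}
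There is an exact action of a finitely generated group on $\OO_\infty$ whose reduced crossed product is not purely infinite.

By~\cite{Os}, there is a finitely generated group $G$ whose Cayley graph contains isometric copies of the graphs of an expander sequence. Use the right invariant word metric, and translate their vertex sets $X_n$ so that $\operatorname{dist}(X_m, X_n) \geq m + n$ for $m \neq n$. Set $X = \bigcup_n X_n$. Let $T_n$ be the projection onto the constant functions on $X_n$. The Laplacian of the graph on $X$ lies in the C*-algebra generated by $\chi_X$ and the translations, and has a spectral gap. So $T = \bigoplus_n T_n$ lies in that algebra too. Its diagonal entries on $X_n$ are $\operatorname{card}(X_n)^{-1}$, which tend to zero.

Let the restricted wreath product $\Z_2 \wr G$ act on $\OO = \OO_\infty$ through~$G$. This action is exact because $\OO$ is simple. Its reduced crossed product is $B_0 = \Cr \big( G, \, \OO \otimes C(\{0,1\}^G) \big)$. Evaluation along the orbit of $\chi_X$ gives an equivariant homomorphism $C(\{0,1\}^G) \to l^\infty(G)$ with $\chi_X$ in its range. We thus get a homomorphism $B_0 \to \pi(B)$ with $T$ in its range. Each $T_n$ has rank one, so Lemma~\ref{L_Ghost} shows that the image of $B_0$ in $M(\mathcal{K})/\mathcal{K}$ has a nonzero commutative corner. Therefore $B_0$ is not purely infinite.
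\end{exa}

\begin{thm}\label{T_Iff}
For a discrete group $G$, the following are equivalent:
\begin{enumerate}
\item\label{T_Iff_1}
$G$ is exact.
\item\label{T_Iff_2}
Reduced crossed products by spectrally free actions of $G$ preserve the class of purely infinite C*-algebras with the ideal property.
\end{enumerate}
\end{thm}

\begin{proof}
That (\ref{T_Iff_1}) implies~(\ref{T_Iff_2}) is in~\cite{PP}, and is a case of Corollary~\ref{C_List}.

Suppose $G$ is not exact. The algebra $\OO \otimes l^\infty(G)$ is purely infinite and has the ideal property, being a direct limit of finite direct sums of copies of~$\OO$. The group acts freely on its primitive ideal space, the Stone--\v{C}ech compactification of~$G$. So on each invariant quotient, every $g \neq 1$ satisfies Kishimoto's condition. The action is therefore spectrally free, by Theorem~2.1 of~\cite{Ki2}.

Some finitely generated subgroup of $G$ is not exact, and so does not have Property~A. By~\cite{RW}, its uniform Roe algebra contains a noncompact positive operator $T_0$ whose matrix entries vanish at infinity. Inductively choose finite subsets $X_n$ of this subgroup, with $\operatorname{dist}(X_m, X_n) \geq m + n$ for $m \neq n$, such that the norms of $T_n = \chi_{X_n} T_0 \chi_{X_n}$ are bounded away from zero. Set $X = \bigcup_n X_n$. Then $T = \bigoplus_n T_n$ differs from $\chi_X T_0 \chi_X$ by a compact operator, so $T \in C^*_{\mathrm{u}}(G)$.

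By Lemma~\ref{L_Ghost}, the image of $T$ generates a nonzero hereditary subalgebra of a quotient of $B$ which embeds in $\prod_n L(l^2(X_n)) \big/ \bigoplus_n L(l^2(X_n))$. It therefore has no infinite projection. By Proposition~2.11 of~\cite{PRo}, this cannot happen if $B$ is purely infinite and has the ideal property.
\end{proof}

The hereditary subalgebra in this proof might have no projections at all, and the argument does not rule out that it is purely infinite. So the following remains open.

\begin{qst}\label{Q_Conv}
Suppose that reduced crossed products by all actions of a discrete group $G$ preserve pure infiniteness. Must $G$ be exact?
\end{qst}

\end{document}
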